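\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Om}{\Omega}
\newcommand{\om}{\omega}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\setm}{\setminus}
\newcommand{\clB}{\overline{B}}
\newcommand{\clG}{\overline{G}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\cp}{cap}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\dist}{dist}

\title{A two-sided Wiener estimate for $p$-harmonic functions\\
with Dirichlet and mixed boundary data}
\author{Claude}
\date{Autonomous unpublished manuscript}

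\begin{document}
\maketitle

\noindent{\small {\bf Abstract}.
We determine, up to constant factors in the exponent, how fast solutions of
$p$-Laplace type equations approach their boundary values in an arbitrary
bounded open set. The exponent is the sum of the Wiener integral and a
capacitary distance, which measures how hard it is to get past the complement.
This gives a necessary and sufficient condition for H\"older regularity of a
boundary point, and shows that H\"older regularity does not depend on the
operator. It also gives the rate of convergence at infinity for the mixed
Dirichlet--Neumann problem in a half-cylinder.}

\medskip
\noindent{\small\emph{Key words and phrases}: Agmon distance, capacity, Hardy
inequality, H\"older regularity, mixed boundary value problem, $p$-Laplace
equation, Wiener criterion.}

\section{Introduction}

A boundary point $x_0$ of a bounded open set $\Om\subset\R^n$ is regular for an
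elliptic equation if solutions of the Dirichlet problem with continuous data
take their prescribed value at $x_0$ as a limit. Wiener~\cite{Wie} described the
regular points for the Laplacian by means of capacity, and
Littman--Stampacchia--Weinberger~\cite{LSW} showed that all uniformly elliptic
linear operators in divergence form have the same regular points. For the
$p$-Laplace equation, and more generally for
\begin{equation}\label{eq-A}
\Div\A(x,\nabla u)=0
\end{equation}
under the assumptions in Section~\ref{s-not}, regularity is equivalent to
\[
\int_0^1\ga(x_0,r)^{1/(p-1)}\,\frac{dr}{r}=\infty,
\]
where $\ga(x_0,r)$ is the capacity density of $\R^n\setm\Om$ in $B(x_0,r)$.
Sufficiency is due to Maz'ya~\cite{Maz70}, and necessity to
Lindqvist--Martio~\cite{LM} for $p>n-1$ and Kilpel\"ainen--Mal\'y~\cite{KM} in
general. Weighted equations are covered by
Heinonen--Kilpel\"ainen--Martio~\cite{HKM} and Mikkonen~\cite{Mik}. For mixed
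problems in a half-cylinder, criteria for the point at infinity were found by
Kerimov--Maz'ya--Novruzov~\cite{KMN} when $p=2$ and by Bj\"orn--Mwasa~\cite{BM}
for all $p>1$.

These criteria decide whether the boundary value is attained. It is equally
natural to ask how fast. Maz'ya's proof bounds the solution by the exponential
of a negative multiple of the Wiener integral; see Kim~\cite{Kim} for a recent
treatment of the Laplacian. This bound cannot be reversed. Since $\ga\le1$, each
dyadic scale contributes a bounded amount to the integral, whereas one almost
closed shell can make the solution arbitrarily small. In particular, the
resulting sufficient condition for H\"older continuity at $x_0$,
\begin{equation}\label{eq-suff}
\liminf_{r\to0}\frac1{\log(1/r)}\int_r^1\ga(x_0,s)^{1/(p-1)}\,\frac{ds}{s}>0,
\end{equation}
is not necessary, cf.\ Maz'ya~\cite{Maz14}. As far as we know, no geometric
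condition that is both necessary and sufficient has been available, even for the
Laplacian.

In this paper we identify the term missing from Maz'ya's estimate. Let
$K\subset\clB(x_0,R)$ be an arbitrary compact set and $D=B(x_0,2R)$. Let $\om$
be the solution of \eqref{eq-A} in $D\setm K$ with boundary values $0$ on $K$
and $1$ on $\partial D$, in the Sobolev sense, extended by $1$ outside $D$. Put
\[
\ga(y,r)=\frac{\cp(K\cap\clB(y,r),B(y,2r))}{\cp(\clB(y,r),B(y,2r))}
\quad\text{and}\quad
W(x)=\int_0^R\ga(x,r)^{1/(p-1)}\,\frac{dr}{r}.
\]

\begin{defi}
Fix $0<\eps<1$. The \emph{capacitary radius} at $y\in\R^n\setm K$ is
\[
\rho(y)=\inf\{r>0:\ga(y,r)>\eps\}\in(0,\infty].
\]
Two points $y,y'\in\R^n\setm K$ form a \emph{step} if
$|y-y'|<\min\{\rho(y),\rho(y')\}$. A \emph{chain} is a finite sequence of points
in which any two consecutive ones form a step. We let $N(x)$ be the least number
of steps in a chain from $x$ to $\R^n\setm D$, and $N(x)=\infty$ if there is no
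such chain.
\end{defi}

Neither $W$ nor $N$ involves $\A$. By \emph{the data} we mean $n$, $p$ and the
structure constants of $\A$ and of its weight. Our main result is the following.

\begin{thm}\label{thm-main}
There is $\eps_0>0$, depending only on the data, such that if $0<\eps\le\eps_0$,
then
\begin{equation}\label{eq-main}
C^{-1}e^{-C(W(x)+N(x))}\le\om(x)\le Ce^{-(W(x)+N(x))/C}
\quad\text{for all }x\in\R^n\setm K,
\end{equation}
where $C$ depends only on the data and $\eps$.
\end{thm}

The two constants in the exponents cannot be made equal, since already at the
vertex of a cone the decay exponent depends on $\A$. A first consequence is a
quantitative form of the Littman--Stampacchia--Weinberger theorem: if $\om'$ is
defined by another operator with the same $p$ and the same weight, then
\[
C^{-1}\om^C\le\om'\le C\om^{1/C},\quad\text{with $C$ independent of $K$.}
\]

Next, let $\Om$ be a bounded open set and $x_0\in\partial\Om$. After a dilation
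we may assume that $\Om\subset B(x_0,1)$. Write $W_R$ and $N_R$ for the above
quantities with $K=\clB(x_0,R)\setm\Om$ and a fixed $\eps\le\eps_0$, and set
\begin{equation}\label{eq-Xi}
\Xi(x)=\inf_{0<R\le1}\Bigl(\log\frac1R+W_R(x)+N_R(x)\Bigr),\quad x\in\Om.
\end{equation}
We denote by $Pf$ the Perron solution of \eqref{eq-A} in $\Om$ with data $f$.

\begin{thm}\label{thm-mod}
If $f\in C(\partial\Om)$ and $|f(y)-f(x_0)|\le|y-x_0|^\vartheta$ on
$\partial\Om$, where $0<\vartheta\le1$, then
\[
|Pf(x)-f(x_0)|\le Ce^{-\vartheta\,\Xi(x)/C},\quad x\in\Om.
\]
Conversely, for $f_0(y)=|y-x_0|$ we have $Pf_0(x)\ge C^{-1}e^{-C\Xi(x)}$ in
$\Om$. Here $C$ depends only on the data and $\eps$.
\end{thm}

Call $x_0$ \emph{H\"older regular} if $Pf(x)-f(x_0)$ is bounded by a multiple of
some positive power of $|x-x_0|$ whenever $f\in C(\partial\Om)$ has this
property on $\partial\Om$.

\begin{cor}\label{cor-Holder}
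The point $x_0$ is H\"older regular for \eqref{eq-A} if and only if
\[
\liminf_{\Om\ni x\to x_0}\frac{\Xi(x)}{\log(1/|x-x_0|)}>0.
\]
In particular, all operators with the same $p$ and the same weight have the same
H\"older regular points.
\end{cor}

Since weights are allowed, these results apply to the mixed problem
of~\cite{BM}. Theorem~\ref{thm-cyl} gives its rate of convergence at infinity
for an arbitrary closed Dirichlet set. It also shows that a Wiener integral
formed with the capacity from~\cite{BM} gives the correct rate by itself when
the Dirichlet set lies on the boundary of the cylinder.

The number $N$ is a discrete relative of Agmon's distance~\cite{Agm}.
Shen~\cite{Shen} proved two-sided bounds of Agmon type for Schr\"odinger
operators whose potentials satisfy doubling and Kato type conditions. For
uniformly fat sets, $N$ is comparable to the quasihyperbolic distance, and decay
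estimates in that setting are well known, see Ancona~\cite{Anc} and
Aikawa~\cite{Aik}. Radii defined by a capacity threshold appear in
Maz'ya--Shubin~\cite{MS}. For a general set $K$, the function $\rho$ is far from
slowly varying. A ball in which $K$ has tiny capacity may, for instance, contain
a narrow tube that is the only passage through a wall.

Our lower bound combines the Wolff potential estimate of~\cite{KM}
and~\cite{Mik} with a count of the changes of scale along a shortest chain. For
the upper bound, Agmon's energy method by itself loses a power of the ratio
between the largest and the smallest scale, and such a loss would destroy
\eqref{eq-main}. We avoid it by adding to the distance a function that counts
the scales at which $K$ is thick, and by examining the maximum point of the
weighted solution.

Section~\ref{s-not} collects the known estimates that we use. The lower bound is
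proved in Section~\ref{s-low}. Section~\ref{s-Hardy} contains a Hardy
inequality, which is applied in Section~\ref{s-up} to obtain the upper bound.
Moduli of continuity are treated in Section~\ref{s-mod} and the mixed problem in
Section~\ref{s-cyl}.

\section{Notation and auxiliary estimates}\label{s-not}

Let $n\ge2$ and $1<p<\infty$. We work in the setting of~\cite{HKM}. Thus $w$ is
a $p$-admissible weight, so that $d\mu=w\,dx$ is doubling and supports a
$p$-Poincar\'e inequality. The mapping $\A(x,q)$, $x,q\in\R^n$, is measurable in
$x$, continuous and strictly monotone in $q$, and satisfies
\[
\A(x,q)\cdot q\ge\alpha w(x)|q|^p,\quad|\A(x,q)|\le\beta w(x)|q|^{p-1},\quad
\A(x,tq)=t|t|^{p-2}\A(x,q)
\]
for a.e.\ $x$, all $q$ and all $t\ne0$. Sobolev spaces and the variational
capacity $\cp=\cp_{p,\mu}$ are taken with respect to $\mu$. We write
$a\lesssim b$ if $a\le Cb$ with $C$ depending only on the data, and $a\simeq b$
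if $a\lesssim b\lesssim a$. From Section~\ref{s-Hardy} on, constants may also
depend on $\eps$.

The \emph{potential} of a compact set $E$ in a ball $U$ is the
$\A$-superharmonic function $v\in H^{1,p}_0(U)$ which is $\A$-harmonic in
$U\setm E$ and equals $1$ quasieverywhere on $E$. It satisfies $0\le v\le1$ and
$\int|\nabla v|^p\,d\mu\lesssim\cp(E,U)$. Thus $1-\om$ is the potential of $K$
in $D$.

Let $B=B(y,r)$. By \cite[Chapter~2]{HKM}, we have
$\cp(\clB,2B)\simeq r^{-p}\mu(B)$ and $\mu(E)\lesssim r^p\cp(E,2B)$ for compact
$E\subset\clB$. Moreover,
\begin{equation}\label{eq-ga}
\ga(y,r)\le C_\la\ga(y',r')\quad\text{if }B(y,r)\subset B(y',r')
\text{ and }r'\le\la r.
\end{equation}
If $2\le\la\le4$ and $f\in H^{1,p}(\la B)$ is continuous and vanishes on
$K\cap\clB$, then Maz'ya's inequality
\begin{equation}\label{eq-MP}
\ga(y,r)\int_{\la B}|f|^p\,d\mu\lesssim r^p\int_{\la B}|\nabla f|^p\,d\mu
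\end{equation}
holds. It follows from the Poincar\'e inequality on testing the capacity with
$1-f/f_{\la B}$ times a cut-off function, where $f_{\la B}$ is the mean value.

We need three estimates from \cite[Chapter~3]{HKM}. A continuous subsolution
$v\ge0$ in $B$ satisfies
\begin{equation}\label{eq-sub}
v(y)^p\lesssim\frac1{\mu(B)}\int_Bv^p\,d\mu.
\end{equation}
There is $p_0>0$ such that $\A$-superharmonic functions $v\ge0$ in $4B$ satisfy
\begin{equation}\label{eq-wH}
\frac1{\mu(B)}\int_{2B}v^{p_0}\,d\mu\lesssim\inf_{2B}v^{p_0}.
\end{equation}
If $v\ge0$ is a supersolution in an open set $U$ and $\zeta\ge0$ is Lipschitz
with compact support in $U$, then
\begin{equation}\label{eq-log}
\int_{\{v>0\}}|\nabla\log v|^p\zeta^p\,d\mu\lesssim\int|\nabla\zeta|^p\,d\mu.
\end{equation}

Let $v\ge0$ be $\A$-superharmonic in $B(y,3r)$, with Riesz measure
$\nu=-\Div\A(x,\nabla v)$. The Wolff potential estimate (\cite{KM}, \cite{Mik},
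\cite[Chapter~21]{HKM}) states that
\begin{equation}\label{eq-Wolff}
v(y)\lesssim\inf_{B(y,r)}v+\int_0^{2r}
\biggl(\frac{s^p\nu(B(y,s))}{\mu(B(y,s))}\biggr)^{1/(p-1)}\frac{ds}{s}.
\end{equation}
If $v$ is $\A$-superharmonic in $U$ and $0\le v\le1$, then also
\begin{equation}\label{eq-Riesz}
\nu(E)\lesssim\cp(E,U)\quad\text{for compact }E\subset U.
\end{equation}
Indeed, if $\phi$ is admissible for this capacity, then testing with
$(2\phi-v)_+$ and using Young's inequality gives
\[
\nu(E)\le\int\bigl(2\beta|\nabla v|^{p-1}|\nabla\phi|-\alpha|\nabla v|^p\bigr)_+\,d\mu
\lesssim\int|\nabla\phi|^p\,d\mu.
\]

We say that $K$ is \emph{regular} if every point of $\partial K$ is regular for
$\R^n\setm K$. Then $\om$, extended by $0$ on $K$, is continuous in $\R^n$ and
$\A$-superharmonic in $\R^n\setm K$. Maz'ya's estimate
\cite[Theorem~6.18]{HKM}, applied at a point of $K$ nearest to $x$ and combined
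with \eqref{eq-ga}, gives
\begin{equation}\label{eq-Mazya}
\om(x)\le Ce^{-W(x)/C}.
\end{equation}

\begin{lem}\label{lem-reg}
It suffices to prove Theorem~\ref{thm-main} for regular $K$.
\end{lem}

\begin{proof}
Let $K_i=\{y\in\clB(x_0,R):\dist(y,K)\le1/i\}$, and mark the associated
quantities by the index $i$. Each $K_i$ is a union of convex bodies, and is
therefore regular by \cite[Theorem~6.31]{HKM}. The potentials of $K_i$ decrease
and are bounded in $H^{1,p}_0(D)$. Their limit is $\A$-harmonic in $D\setm K$
and equals $1$ quasieverywhere on $K$, so $\om_i\to\om$ outside $K$. Also
$\ga_i\searrow\ga$ pointwise, and hence $W_i\to W$ outside $K$. As $N_i\ge N$,
the upper bound passes to the limit.

For the lower bound, let $y\notin K$ and $0<s<\rho(y)$. Only finitely many of
the balls $\clB(y,2^{-j}s)$, $j\ge0$, meet $K_i$, uniformly for large $i$. By
\eqref{eq-ga}, there is thus $C_0$, depending only on the data, such that
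$\ga_i(y,r)\le C_0\eps$ for all $r\le s$ when $i$ is large. Consequently, any
given chain for $K$ and $\eps$ is a chain for $K_i$ and $C_0\eps$ when $i$ is
large. It remains to divide $\eps_0$ by $C_0$ and let $i\to\infty$.
\end{proof}

For $L\ge2$, define $\om^L$ in the same way as $\om$, but with $D$ replaced by
$B(x_0,LR)$.

\begin{lem}\label{lem-L}
If $K$ is regular, then $\om^L\ge C^{-1}L^{-C}\om$ in $\R^n$.
\end{lem}

\begin{proof}
The function $\om^L$ is $\A$-superharmonic outside $K$ and equals $1$ outside
$B(x_0,LR)$. Apply \eqref{eq-wH} in $O(\log L)$ overlapping balls of the form
$2B=B(y,|y-x_0|/4)$, with centres on a ray from $x_0$. This gives
$\om^L\ge C^{-1}L^{-C}$ outside $D$. The comparison principle in $D\setm K$
concludes the proof.
\end{proof}

\section{Propagating lower bounds along chains}\label{s-low}

In this section $K$ is regular. For a ball $B=B(y,r)$, let
\[
m(B)=m(y,r)=\max\bigl\{t:\mu(B\cap\{\om\ge t\})\ge\tfrac12\mu(B)\bigr\}
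\]
be the median of $\om$. A ball contained in $\frac34B$ and of radius at least
$r/16$ will be called a \emph{part} of $B$.

\begin{lem}\label{lem-part}
Let $B=B(y,r)$ and assume that $\ga(y,r)\le\eps$. Let $B_1$ be a part of $B$
with $t=m(B_1)>0$. Then for $\la\ge1$, the set
$E_\la=\{\om\le e^{-\la}t\}\cap\frac34\clB$ satisfies
\begin{equation}\label{eq-El}
\cp(E_\la,2B)\lesssim Q:=(\la^{-p}+\eps)r^{-p}\mu(B).
\end{equation}
If $\eps$ is sufficiently small, then $m(B_1)\simeq m(B_2)$ for any two parts
of $B$.
\end{lem}

\begin{proof}
Choose a Lipschitz function $0\le\phi\le1$, compactly supported in $2B$ and
equal to $1$ near $K\cap\clB$, such that
$\int|\nabla\phi|^p\,d\mu\lesssim\eps r^{-p}\mu(B)$. Then
$\int\phi^p\,d\mu\lesssim r^pQ$. Let $\eta\in C_0^\infty(B)$ be a cut-off
function equal to $1$ on $\frac78B$, and put
\[
f=\min\{1,\la^{-1}\log_+(t/\om)\}.
\]
Estimate \eqref{eq-log} with $\zeta=\eta(1-\phi)$ shows that
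\[
\int_{\frac78B}|\nabla((1-\phi)f)|^p\,d\mu
\lesssim\la^{-p}\int|\nabla\zeta|^p\,d\mu+\int|\nabla\phi|^p\,d\mu\lesssim Q.
\]
Since $f$ vanishes on half of $B_1$, the Poincar\'e inequality gives
$\int_{\frac78B}((1-\phi)f)^p\,d\mu\lesssim r^pQ$. The function $\phi+(1-\phi)f$
equals $1$ on $E_\la$. Multiplying it by a cut-off function supported in
$\frac78B$, we obtain \eqref{eq-El}.

It follows that $\mu(E_\la)\lesssim(\la^{-p}+\eps)\mu(B)$. For large $\la$ and
small $\eps$, this is less than $\frac12\mu(B_2)$, and so
$m(B_2)\ge e^{-\la}m(B_1)$. The roles of $B_1$ and $B_2$ can be interchanged.
\end{proof}

\begin{lem}\label{lem-moves}
There is $\eps_1>0$, depending only on the data, such that the following holds
for $\eps\le\eps_1$. If $0<r'\le r<\frac12\rho(y)$, then
\begin{align}
m(y,r)&\ge C^{-1}(r'/r)^C\,m(y,r'),\label{eq-out}\\
m(y,r')&\ge C^{-1}\exp\biggl(-C\int_{r'}^r\ga(y,s)^{1/(p-1)}\,\frac{ds}{s}\biggr)
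m(y,r).\label{eq-in}
\end{align}
If $s$ is finite and $|y-y'|<s\le\min\{\rho(y),\rho(y')\}$, then
\begin{equation}\label{eq-side}
m(y,s/4)\simeq m(y',s/4).
\end{equation}
\end{lem}

\begin{proof}
For $r'\ge r/2$, both $B(y,r')$ and $B(y,r)$ are parts of $B(y,2r)$, and thus
have comparable medians. Iteration gives \eqref{eq-out}. For \eqref{eq-side},
note that $B(\frac12(y+y'),s/8)$ is a part of both $B(y,7s/8)$ and $B(y',7s/8)$.

To prove \eqref{eq-in}, it is enough to find $c_0>0$ such that
$m(y,r')\gtrsim m(y,r)$ whenever the integral is at most $c_0$, since $[r',r]$
can be split into such intervals. We may assume that $r'<r/2$ and
$t=m(y,r)>0$. For $\la\ge1$, let
\[
E=(K\cap\clB(y,r))\cup(\{\om\le e^{-\la}t\}\cap\partial B(y,r)).
\]
Let $v$ be the potential of $E$ in $B(y,4r)$, with Riesz measure $\nu$. The
comparison principle in $B(y,r)\setm E$ gives
\begin{equation}\label{eq-cmp}
\om\ge e^{-\la}t(1-v)\quad\text{a.e.\ in }B(y,r).
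\end{equation}
By \eqref{eq-El} for the ball $B(y,2r)$ and the Poincar\'e inequality,
\[
\inf_{B(y,r/2)}v\lesssim\la^{-1}+\eps^{1/p}.
\]
Since $\nu$ is carried by $E$, estimate \eqref{eq-Riesz} shows that
\[
\nu(B(y,s))\lesssim\ga(y,s)s^{-p}\mu(B(y,s))\quad\text{for }s<r.
\]

Let $\tilde v\le v$ be the Poisson modification of $v$ in $B(y,r')$, see
\cite[Lemma~7.14]{HKM}, and let $\tilde\nu$ be its Riesz measure. Then
$\tilde\nu(B(y,s))=0$ for $s\le r'$. For $s>r'$ we have
$\tilde\nu(B(y,s))=\nu(B(y,s))$, because $\tilde v=v$ outside $B(y,r')$ and we
can test with functions that equal $1$ near $\clB(y,r')$. The minimum principle
and \eqref{eq-Wolff}, with radius $r/2$, now yield
\[
\inf_{B(y,2r')}v\le\min_{\partial B(y,r')}v\le\tilde v(y)
\lesssim\la^{-1}+\eps^{1/p}+c_0.
\]
Fix $\la$ large and $\eps_1$, $c_0$ small. Then \eqref{eq-wH} shows that
$v\le\frac12$ on at least half of $B(y,r')$. By \eqref{eq-cmp}, we get
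$m(y,r')\ge\frac12e^{-\la}t$.
\end{proof}

The next proof shows that in a shortest chain, the changes of scale are paid for
by the number of steps, except for those around $x$ itself.

\begin{prop}\label{prop-low}
If $\eps\le\eps_1$, then $\om(x)\ge C^{-1}e^{-C(W(x)+N(x))}$ for $x\notin K$.
\end{prop}

\begin{proof}
We may assume that $x\in D$ and $N(x)<\infty$. Let $x=y_0,y_1,\ldots,y_{N(x)}$
be a shortest chain to $\R^n\setm D$, and put
\[
\rho_i=\min\{\rho(y_i),8R\},\quad m_i=m(y_i,\rho_i/4),\quad
\ell_i=|y_i-y_{i+1}|.
\]
Let $M$ be the first index with $\rho_M=8R$, and $M=N(x)$ if there is none. Then
$\rho_M\ge R$, and $\ell_i<\min\{\rho_i,\rho_{i+1}\}$ for $i<M$.

Move from $y_M$ the distance $\rho_M/2$ directly away from $x_0$. The ball with
this centre and radius $\rho_M/8$ lies outside $D$, where $\om=1$, and it is a
part of $B(y_M,7\rho_M/8)$. Hence $m_M\gtrsim1$, by Lemma~\ref{lem-part}.

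Let $i<M$. If $\rho_i\le\rho_{i+1}$, use \eqref{eq-in} at $y_{i+1}$ followed by
\eqref{eq-side}. Otherwise use \eqref{eq-side} followed by \eqref{eq-out} at
$y_i$. Since $\ga\le1$, we get in both cases
\[
m_i\ge C^{-1}\exp\biggl(-C\int_0^{8R}J_i(s)\,\frac{ds}{s}\biggr)m_{i+1},
\]
where
\[
J_i(s)=\begin{cases}
\ga(y_{i+1},s)^{1/(p-1)}&\text{if }\rho_i<s\le\rho_{i+1},\\
1&\text{if }\rho_{i+1}<s\le\rho_i,\\
0&\text{otherwise.}\end{cases}
\]
Letting $r'\to0$ in \eqref{eq-in} at $x$ gives $\om(x)\ge C^{-1}e^{-CW(x)}m_0$.
With $J=\sum_{i<M}J_i$, it therefore remains to show that
\begin{equation}\label{eq-J}
\int_0^{8R}J(s)\,\frac{ds}{s}\lesssim1+M+W(x).
\end{equation}

The interval $(R,8R]$ contributes at most $M\log8$. Fix $s\le R$ and let
\[
\Lambda(s)=\sum_{i<M,\ \ell_i<s}\frac{\ell_i}{s},\quad\text{so that}\quad
\int_0^\infty\Lambda(s)\,\frac{ds}{s}\le M.
\]
Call an index $i\le M$ \emph{low} if $\rho_i<s$. The index $M$ is not low. Only
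steps that enter or leave a maximal run of low indices contribute to $J(s)$.
Every step with a low end is shorter than $s$, and different runs involve
different steps.

Consider a maximal run $j+1,\ldots,k-1$ with $j\ge0$. It contributes at most $2$
to $J(s)$. We have $|y_j-y_k|\ge s$, since otherwise $y_j$ and $y_k$ would form
a step and the chain could be shortened. Hence the run contributes at least $1$
to $\Lambda(s)$.

An initial run $0,\ldots,k-1$ contributes $\ga(y_k,s)^{1/(p-1)}\le1$ to $J(s)$.
If $|x-y_k|\ge s$, then it again contributes at least $1$ to $\Lambda(s)$. If
not, then $\ga(y_k,s)\lesssim\ga(x,2s)$ by \eqref{eq-ga}. Thus
\[
J(s)\le2\Lambda(s)+C\ga(x,2s)^{1/(p-1)},
\]
and \eqref{eq-J} follows.
\end{proof}

\section{A Hardy inequality for arbitrary compact sets}\label{s-Hardy}

Fix $0<\eps<1$ and let $r_j=2^{3-j}R$, $j=0,1,\ldots$\,. By \eqref{eq-ga}, there
is $\eps'>0$ such that $\ga(y,r_j)>\eps'$ whenever $\ga(y,s)>\eps$ and
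$s\le r_j<2s$. Let $Z_j$ be a maximal $r_j$-separated subset of the bounded set
$\{z:\ga(z,r_j)>\eps'\}$. Define
\[
\chi_{j,z}(y)=\min\{1,(3-|y-z|/r_j)_+\}\quad\text{and}\quad
t_j=\max_{z\in Z_j}\chi_{j,z},
\]
with $t_j=0$ if $Z_j$ is empty. Then $t_j$ is $(1/r_j)$-Lipschitz and vanishes
at distance $\ge4r_j$ from $K$. Moreover,
\begin{equation}\label{eq-t}
t_j=1\text{ in }B(y,r_j)\quad\text{if }\ga(y,s)>\eps\text{ and }s\le r_j<2s.
\end{equation}
Let $a=2/(p-1)$, so that $ap=a+2$, and put
\[
S_k=\sum_{j=0}^kt_j^{a+2},\quad S=\sum_{j=0}^\infty t_j^{a+2},\quad
\sigma=\max_{j\ge0}\frac{t_j^a}{r_j}.
\]
Thus $S(y)$ counts the scales at which $K$ is thick near $y$. Locally in
$\R^n\setm K$, only finitely many $t_j$ are nonzero, so $S$ and $\sigma$ are
locally Lipschitz and continuous there, respectively. The Lipschitz constant of
$S_k$ is $\lesssim1/r_k$. Since $t_j\le\min\{1,(\sigma r_j)^{1/a}\}$, we have
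a.e.\ in $\R^n\setm K$,
\begin{equation}\label{eq-gradS}
|\nabla S|\lesssim\sum_j\frac{t_j^{a+1}}{r_j}
\le\sigma\sum_{\sigma r_j\le1}(\sigma r_j)^{1/a}+\sum_{\sigma r_j>1}\frac1{r_j}
\lesssim\sigma.
\end{equation}

For uniformly fat sets, the following lemma is the Hardy inequality of
Ancona~\cite{Anc}, Lewis~\cite{Lew} and Wannebo~\cite{Wan}. We adapt Wannebo's
absorption argument, with $e^{bS}$ in place of a power of the distance to $K$.
Hardy inequalities with a capacitary distance are discussed by
Maz'ya~\cite{Maz18}, and we claim no priority for this auxiliary result.

\begin{lem}\label{lem-Hardy}
If $f\in H^{1,p}(\R^n)$ is continuous and has compact support in $\R^n\setm K$,
then
\[
\int|f|^p\sigma^p\,d\mu\lesssim\int|\nabla f|^p\,d\mu.
\]
\end{lem}

\begin{proof}
Let $0<b\le1$. The implicit constants below do not depend on $b$. For
$z\in Z_k$, the function $\chi_{k,z}^{a+2}$ is an average of the characteristic
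functions of $B(z,\la r_k)$, $2\le\la\le3$. Hence \eqref{eq-MP} gives
\[
r_k^{-p}\int|f|^p\chi_{k,z}^{a+2}\,d\mu
\lesssim\int|\nabla f|^p\chi_{k,z}^{a+2}\,d\mu.
\]
The balls $B(z,3r_k)$, $z\in Z_k$, have bounded overlap, and $S_k$ has bounded
oscillation on each of them. Therefore
\begin{equation}\label{eq-Hk}
r_k^{-p}\int|f|^pt_k^{a+2}e^{bS_k}\,d\mu
\lesssim\int|\nabla f|^pt_k^{a+2}e^{bS_k}\,d\mu.
\end{equation}
We sum over $k$. On the right-hand side, comparison with an integral shows that
\[
\sum_kt_k^{a+2}e^{bS_k}\le e\int_0^Se^{bs}\,ds\le\frac eb\,e^{bS}.
\]
For the left-hand side, consider a point at which $\sigma=t_k^a/r_k>0$. There
$t_j^a\le2^{k-j}$ for $j>k$, so $S\le S_k+1$ and
$\sigma^pe^{bS}\le e\,r_k^{-p}t_k^{a+2}e^{bS_k}$. Thus \eqref{eq-Hk} implies that
\[
\int|f|^p\sigma^pe^{bS}\,d\mu\lesssim\frac1b\int|\nabla f|^pe^{bS}\,d\mu.
\]
Replacing $f$ by $fe^{-bS/p}$ and using \eqref{eq-gradS}, we obtain
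\[
\int|f|^p\sigma^p\,d\mu\lesssim\frac1b\int|\nabla f|^p\,d\mu
+b^{p-1}\int|f|^p\sigma^p\,d\mu.
\]
The last integral is finite, and since $p>1$ it is absorbed when $b$ is small.
\end{proof}

\section{The upper bound}\label{s-up}

We keep the notation from Section~\ref{s-Hardy} and assume that $K$ is regular.
First we replace the integer-valued function $N$ by a locally Lipschitz one.

\begin{lem}\label{lem-d}
\textup{(a)} If $y\notin K$ and $S(y)=0$, then $N(y)\le1$.

\textup{(b)} Let $M\ge1$ and $N^M=\min\{N,M\}$. There is a locally Lipschitz
function $d$ on $\R^n\setm K$ such that $N^M-1\le d\le N^M$ and
$|\nabla d|\le4\sigma$ a.e.
\end{lem}

\begin{proof}
(a) We may assume that $y\in D$. Choose $y'$ with $|y'-x_0|=3R$ and
$|y-y'|\le3R$. By \eqref{eq-t}, we have $\rho(y)\ge4R$. Suppose that
$\ga(y',s)>\eps$ for some $s\le4R$. Then $s\ge2R$, and \eqref{eq-t} provides $j$
with $r_j\ge2R$ and $t_j>0$ in $B(y',2r_j)$. This ball contains $y$, which
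contradicts $S(y)=0$. So $\rho(y')\ge4R$, and $y$, $y'$ form a step.

(b) Let $\Gamma\subset\overline D\setm K$ be a rectifiable arc with end points
$y$ and $y'$, and let $\ell=|y-y'|\le4R$. Suppose that $\rho(y)\le\ell$. Then
$\ga(y,s)>\eps$ for some $s<3\ell/2$. By \eqref{eq-t}, there is $r_j<3\ell$ such
that $\sigma\ge1/r_j$ in $B(y,r_j)$, and hence $\int_\Gamma\sigma\,ds>\frac13$.
The same applies to $y'$. So if $\int_\Gamma\sigma\,ds\le\frac14$, then $y$ and
$y'$ form a step.

Now take any rectifiable curve $\Gamma\subset\R^n\setm K$ from $y$ to $y'$. Stop
it when it first leaves $D$, if it does, and divide it into arcs as above. This
gives
\[
N^M(y)\le N^M(y')+1+4\int_\Gamma\sigma\,ds.
\]
Let $d(y)$ be the infimum of $N^M(y')+4\int_\Gamma\sigma\,ds$ over all such $y'$
and $\Gamma$. This function has the required properties.
\end{proof}

\begin{prop}\label{prop-up}
We have $\om(x)\le Ce^{-N(x)/C}$ for all $x\notin K$.
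\end{prop}

\begin{proof}
Let $\tau>0$ and $M\ge1$, and let $d$ be as in Lemma~\ref{lem-d}. The function
$u=(\om^{50}-\tau)_+$ is a continuous subsolution in $B(x_0,50R)$ and vanishes
near $K$. For $0<\de<\frac12$, put
\[
\psi=\de(S+d/16)\quad\text{and}\quad g=ue^\psi,
\]
with $g=0$ on $K$. Then $|\nabla\psi|\lesssim\de\sigma$, by \eqref{eq-gradS}.
The continuous function $g$ attains its maximum over $\clB(x_0,50R)$. Assume
that the maximum is positive and is attained at $y$.

We claim that $S(y)=0$ if $\de$ is small enough, depending only on the data and
$\eps$. Granting this, Lemma~\ref{lem-d} gives $g\le g(y)\le e$, and so
$u\lesssim e^{-\de N^M/16}$. The proposition then follows from Lemma~\ref{lem-L}
on letting $\tau\to0$ and $M\to\infty$.

Suppose therefore that $S(y)>0$. Multiplying $u$ by a constant, we can assume
that $g\le g(y)=1$. Let $k$ be the largest index with $t_k(y)>0$, let $r=r_k$,
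and choose $z\in Z_k$ with $|y-z|<3r$. Put $B=B(z,4r)$ and note that
$B(z,5r)\subset B(x_0,50R)$. We shall derive two incompatible estimates for
\[
E=B\cap\{g\ge1-\de\}.
\]

\emph{Step 1. We show that $\mu(E)\gtrsim\mu(B)$.}
Fix $0<\theta<\frac12$, depending only on $p$, such that
$|S_k-S_k(y)|\le\frac18$ in $B_0=B(y,\theta r)\subset B$. Let $S^*=S-S_k$, so
that $S^*(y)=0$.

Let $y'\in B_0\setm K$ and $S^*(y')\le\frac12$. Then $t_j(y')<1$ for all $j>k$,
and \eqref{eq-t} shows that $\rho(y')\ge r/2$. This applies also to $y$. Hence
$y$ and $y'$ form a step, and $|d(y)-d(y')|\le2$. It follows that
\begin{equation}\label{eq-psi}
|\psi(y')-\psi(y)-\de S^*(y')|\le\de/4.
\end{equation}
Let $U=ue^{\psi(y)}$. As $g\le1$, we get from \eqref{eq-psi} that
\[
U\le e^{\de/4-\de S^*}\quad\text{in }(B_0\setm K)\cap\{S^*\le\tfrac12\}.
\]

Define $v=(U-e^{-\de/8})_+$ in the open set
$O=(B_0\setm K)\cap\{S^*<\frac12\}$, and $v=0$ in $B_0\setm O$. At a point of
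$B_0\cap\partial O$, either $U=0$, or $S^*=\frac12$ and $U\le e^{-\de/4}$. In
both cases $v$ vanishes near that point. Thus $v$ is a continuous subsolution in
$B_0$, and
\[
v(y)=1-e^{-\de/8}\ge\de/16,\qquad0\le v\le e^{\de/4}-e^{-\de/8}\le\de.
\]
Now \eqref{eq-sub} gives $\mu(\{v>0\})\gtrsim\mu(B_0)\gtrsim\mu(B)$, with
constants independent of $\de$. On $\{v>0\}$ we have
$g\ge e^{-3\de/8}\ge1-\de$, by \eqref{eq-psi}. This completes Step~1.

\emph{Step 2. We show that $\mu(E)\lesssim(\log(1/2\de))^{-p}\mu(B)$ for small
$\de$.}
Let $\eta\in C_0^\infty(B(z,5r))$ satisfy $0\le\eta\le1$, $\eta=1$ on $B$ and
$|\nabla\eta|\le2/r$. Put
\[
X=e^\psi\nabla u=\nabla g-g\nabla\psi.
\]
Testing the subsolution $u$ with $ue^{p\psi}\eta^p$ and using Young's
inequality, we obtain
\[
\int|X|^p\eta^p\,d\mu\lesssim\int g^p(|\nabla\eta|^p+\eta^p|\nabla\psi|^p)\,d\mu.
\]
Together with Lemma~\ref{lem-Hardy}, this yields
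\[
\int(g\eta\sigma)^p\,d\mu\lesssim\int|\nabla(g\eta)|^p\,d\mu
\lesssim r^{-p}\mu(B)+\de^p\int(g\eta\sigma)^p\,d\mu.
\]
The integrals are finite because $g$ vanishes near $K$. For small $\de$, we thus
have
\begin{equation}\label{eq-gs}
\int(g\eta\sigma)^p\,d\mu\lesssim r^{-p}\mu(B).
\end{equation}

Next, let $h=1+\de-g\ge\de$ and $\Phi=h^{1-p}-(1+\de)^{1-p}$. Then
\[
0\le\Phi\le\min\{h^{1-p},(p-1)gh^{-p}\}\quad\text{and}\quad
\nabla\Phi=(p-1)h^{-p}(X+g\nabla\psi).
\]
Test with $\Phi e^{(p-1)\psi}\eta^p$, which vanishes near $K$. Since
$e^{(p-1)\psi}\A(x,\nabla u)=\A(x,X)$, we get
\[
\int\Bigl(\frac{|X|\eta}{h}\Bigr)^p\,d\mu\lesssim
\int\Bigl(\frac{|X|\eta}{h}\Bigr)^{p-1}
\Bigl(\frac{g\eta|\nabla\psi|}{h}+|\nabla\eta|\Bigr)\,d\mu.
\]
Here $|\nabla\psi|/h\lesssim\sigma$, uniformly in $\de$. The function
$f=\log((1+\de)/h)$ satisfies $|\nabla f|\le(|X|+g|\nabla\psi|)/h$. So Young's
inequality and \eqref{eq-gs} show that
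\[
\int_B|\nabla f|^p\,d\mu\lesssim r^{-p}\mu(B).
\]
As $f=0$ on $K$ and $\ga(z,r)>\eps'$, it follows from \eqref{eq-MP} that
$\int_Bf^p\,d\mu\lesssim\mu(B)$. Since $f\ge\log(1/2\de)$ on $E$, Step~2 is
complete.

The two steps contradict each other when $\de$ is small. This proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
By Lemma~\ref{lem-reg}, we can assume that $K$ is regular. The lower bound is
Proposition~\ref{prop-low}. The upper bound is the geometric mean of
\eqref{eq-Mazya} and the estimate in Proposition~\ref{prop-up}.
\end{proof}

\section{Moduli of continuity and H\"older regularity}\label{s-mod}

\begin{proof}[Proof of Theorem~\ref{thm-mod}]
For $0<R\le1$, let $\om_R$ be the function $\om$ for
$K=\clB(x_0,R)\setm\Om$. It is $\A$-superharmonic in $\Om$, and it tends to $1$
at all points of $\partial\Om\setm B(x_0,2R)$. Hence $(2R)^\vartheta+\om_R$
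belongs to the upper Perron class of $\pm(f-f(x_0))$, and
\[
|Pf-f(x_0)|\le(2R)^\vartheta+\om_R\quad\text{in }\Om.
\]
Given $x\in\Om$, note that $\Xi(x)$ is finite, since $N_R(x)=0$ for small $R$.
Choose $R=e^{-\Xi(x)/2}$. Then $W_R(x)+N_R(x)\ge\Xi(x)/2$ by \eqref{eq-Xi}, and
Theorem~\ref{thm-main} gives the first estimate.

Conversely, fix $0<R\le1$ and let $L=2/R$. Let $K_i$ be the regular sets from
the proof of Lemma~\ref{lem-reg}. The corresponding function $\om_i^L$ is
continuous and $\A$-subharmonic in $B(x_0,2)$. It is at most $1$ and vanishes on
$\partial\Om\cap\clB(x_0,R)$, so $R\om_i^L\le f_0$ on $\partial\Om$. Therefore
$Pf_0\ge R\om_i^L$ in $\Om$. Applying Lemma~\ref{lem-L} and letting
$i\to\infty$, we obtain
\[
Pf_0(x)\ge C^{-1}R^C\om_R(x)\ge C^{-1}e^{-C(\log(1/R)+W_R(x)+N_R(x))},
\]
with a larger $C$ in the last expression. Now take the supremum over $R$.
\end{proof}

Corollary~\ref{cor-Holder} is immediate: the first estimate in
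Theorem~\ref{thm-mod} gives sufficiency and the second one necessity. To compare
two operators, choose an $\eps$ that is admissible for both.

The next example, of the kind considered in~\cite{Maz14}, shows how the term $N$
accounts for the failure of \eqref{eq-suff} as a necessary condition.

\begin{example}
Let $w\equiv1$, $1<p<n$, and let $\eps$ be small. First let $K$ be the sphere
$\partial B(0,R)$ with an open cap of radius $\de R$ removed, $\de<\frac14$.
Then $\ga(z,r)\gtrsim1$ for $z\in K$ and $r\le4R$. By \eqref{eq-ga},
\[
\rho(y)\le\tfrac32\dist(y,K)\quad\text{when }\dist(y,K)\le8R.
\]
So the segment corresponding to a step of length $\ell$ in a shortest chain
stays at distance at least $\ell/6$ from $K$, and has bounded quasihyperbolic
length. The chain must pass through the hole, and therefore
$N(x)\gtrsim\log(1/\de)$ for $|x|\le R/2$.

Now let $R_j=\exp(-2^j)$, $j\ge1$, and let $\Sigma_j$ be such a sphere with
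$R=\de=R_j$. Put
\[
\Om=B(0,1)\setm\Bigl(\{0\}\cup\bigcup_j\Sigma_j\Bigr).
\]
The integral in \eqref{eq-suff} at $x_0=0$ is comparable to $\log\log(1/r)$ as
$r\to0$, so \eqref{eq-suff} fails. Let $R_{j+1}<|x|\le R_j$ with $j\ge2$. If
$R<R_{j-1}$, then $\log(1/R)\ge2^{j-1}$. Otherwise $\Sigma_{j-1}$ is included in
the set defining $N_R$, and $N_R(x)\gtrsim2^{j-1}$. Hence
$\Xi(x)\gtrsim\log(1/|x|)$, and $0$ is H\"older regular for every operator $\A$
with $w\equiv1$.
\end{example}

\section{The mixed problem in a half-cylinder}\label{s-cyl}

We first give a condition under which Maz'ya's estimate is sharp by itself.

\begin{prop}\label{prop-cone}
Let $K\subset\clB(x_0,R)$ be compact. Assume that there are a unit vector
$\mathbf e$ and $0<\theta<1$ such that $B(x_0+s\mathbf e,\theta s)\cap K$ is
empty for all $s>0$. Then for $0<r\le R$,
\[
C^{-1}e^{-CV(r)}\le\om(x_0+r\mathbf e)\le Ce^{-V(r)/C},\quad\text{where }
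V(r)=\int_r^R\ga(x_0,s)^{1/(p-1)}\,\frac{ds}{s},
\]
and $C$ depends only on the data and $\theta$.
\end{prop}

\begin{proof}
Take $\eps=\eps_0$ and allow constants to depend on $\theta$. Write
$y_s=x_0+s\mathbf e$. We have $\ga(y_s,t)=0$ for $t<\theta s$, while
\eqref{eq-ga} gives
\begin{equation}\label{eq-shift}
\ga(y_s,t)\le C_1\ga(x_0,t+s)\quad\text{and}\quad
\ga(x_0,t)\le C_1\ga(y_s,t+s)\quad\text{for }t\ge\theta s.
\end{equation}
Hence $1+W(y_r)\simeq1+V(r)$. In view of Theorem~\ref{thm-main}, it suffices to
show that $N(y_r)\lesssim1+V(r)$.

Cover $[r,2R]$ by the intervals $[2^jr,2^{j+1}r]$, $j\ge0$. Call such an
interval bad if $\ga(x_0,t)>\eps/C_1$ for some $t\in[2^jr,6\cdot2^jr]$. In that
case $\ga(x_0,\cdot)\gtrsim1$ on $[6\cdot2^jr,12\cdot2^jr]$, so the number of
bad intervals is $\lesssim1+V(r)$. Since $\rho(y_s)\ge\theta s$, each of them is
crossed in a bounded number of steps along the ray.

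Let $[s,s']$ be a union of consecutive intervals that are not bad. Then
$\ga(x_0,\cdot)\le\eps/C_1$ on $[s,3s']$. By \eqref{eq-shift}, both $\rho(y_s)$
and $\rho(y_{s'})$ are at least $2s'$. Thus $[s,s']$ is crossed in one step, and
the required bound follows.
\end{proof}

We now recall the setting of~\cite{BM}. Let $B'$ be the open unit ball in
$\R^{n-1}$ and $G=B'\times(0,\infty)$. Let $F\subset\clG$ be closed and contain
the base of $G$, and assume that $F$ and $G\setm F$ are unbounded. Let $f$ be
continuous on $F_0=F\cap\partial(G\setm F)$, with a finite limit $f(\infty)$ at
infinity. We denote by $u_f$ the bounded solution of $\Delta_pu=0$ in
$G\setm F$, with Dirichlet data $f$ on $F_0$ and zero Neumann data on
$\partial G\setm F$, constructed in \cite[Theorem~1.1]{BM}.

The change of variables used in~\cite{BM}, with the parameter $\kappa=\log2$, is
\[
T(x)=\frac{2^{-x_n}}{1+|x'|^2}\,(2x',1-|x'|^2),\quad x=(x',x_n).
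\]
For $E\subset\clG$, let $\widetilde E$ be the union of $T(E)$ and its mirror
image in the hyperplane $\xi_n=0$. Put
\[
\Om=B(0,1)\setm(\widetilde F\cup\{0\}).
\]
By \cite[Sections~4--6]{BM}, the even extension of $u_f\circ T^{-1}$ solves an
equation \eqref{eq-A} in $\Om$ with the $p$-admissible weight
$w(\xi)=|\xi|^{p-n}$. It is a uniform limit of Sobolev solutions whose Lipschitz
boundary data converge uniformly to the transformed data $\tilde f$, where
$\tilde f(0)=f(\infty)$. Sobolev and Perron solutions agree for Lipschitz data
\cite[Chapter~9]{HKM}, so this extension equals $P\tilde f$. Outside $B(0,1)$ we
set $\A(\xi,q)=w(\xi)|q|^{p-2}q$. Let $\Xi$ be given by \eqref{eq-Xi} for this
$\Om$ and $x_0=0$, with $\eps=\eps_0$.

Let $G_t=\overline{B'}\times(t,\infty)$, and let $\cp_{p,G_t}$ be the Neumann
capacity from \cite[Definition~7.1]{BM}. For compact $E\subset G_t$, it is the
infimum of $\int_{G_t}|\nabla v|^p\,dx$ over $v\in C_0^\infty(\R^n)$ such that
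$v\ge1$ on $E$ and $v=0$ on $\clG\setm G_t$. By \cite[Lemmas~7.5 and~7.6]{BM},
the capacity density of $\R^n\setm\Om$ at the origin satisfies
\begin{equation}\label{eq-cyl}
\ga(0,2^{-s})\simeq\cp_{p,G_{s-1}}(F\cap\clG_s),\quad s\ge1.
\end{equation}

\begin{thm}\label{thm-cyl}
The following statements hold with $C$ depending only on $n$ and $p$.

\textup{(a)} If $|f(x)-f(\infty)|\le2^{-\vartheta x_n}$ on $F_0$, where
$0<\vartheta\le1$, then
\[
|u_f(x)-f(\infty)|\le Ce^{-\vartheta\,\Xi(T(x))/C}\quad\text{in }G\setm F.
\]
For $f(x)=2^{-x_n}$, also $u_f(x)\ge C^{-1}e^{-C\Xi(T(x))}$. Consequently, all
exponentially convergent Dirichlet data have exponentially convergent solutions
if and only if
\[
\liminf_{G\setm F\ni x\to\infty}\frac{\Xi(T(x))}{x_n}>0.
\]

\textup{(b)} Assume that $F$ is the union of the closed base and a closed set
$F'\subset\partial B'\times[1,\infty)$. Let $f=1$ on the base and $f=0$ on $F'$.
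Then for $t\ge1$,
\[
C^{-1}e^{-CI(t)}\le u_f(0,t)\le Ce^{-I(t)/C},\quad\text{where }
I(t)=\int_1^t\cp_{p,G_{s-1}}(F\cap\clG_s)^{1/(p-1)}\,ds.
\]
\end{thm}

\begin{proof}
Since $|T(x)|=2^{-x_n}$, part (a) is Theorem~\ref{thm-mod} for $\Om$ and
$x_0=0$. In (b), we have $u_f=\om\circ T$ with $x_0=0$, $R=\frac12$ and
$K=\widetilde{F'}\cup\{0\}$. This set lies in the hyperplane $\xi_n=0$, and
$T(0,t)=(0,2^{-t})$. Proposition~\ref{prop-cone} therefore applies along the
$\xi_n$-axis with $\theta=\frac12$. By \eqref{eq-cyl}, we have
$V(2^{-t})\simeq I(t)$.
\end{proof}

We finish with a mixed problem whose solution converges faster than any power of
$t$, but not exponentially.

\begin{example}
In Theorem~\ref{thm-cyl}\,(b), let
$F'=\bigcup_{j\ge1}\partial B'\times[2^j,2^j+1]$. For $j\ge2$ and
$2^{j-1}+1<s\le2^j$,
\[
\cp_{p,G_{s-1}}(F\cap\clG_s)\simeq(2^j-s+1)^{1-p}.
\]
The upper bound is obtained from a function that is linear in $x_n$ on
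$[s-1,2^j]$ and constant thereafter. For the lower bound, let $v$ be admissible
and have small energy. By the trace and Poincar\'e inequalities, its mean over
$B'\times[2^j,2^j+1]$ is at least $\frac12$, and H\"older's inequality in the
$x_n$-direction gives the estimate.

Thus $[2^{j-1},2^j]$ contributes an amount comparable to $j$ to $I$, and
$I(t)\simeq(\log t)^2$ for large $t$. For every $p>1$, we conclude that
\[
C^{-1}e^{-C(\log t)^2}\le u_f(0,t)\le Ce^{-(\log t)^2/C},\quad t\ge2.
\]
\end{example}

\end{document}
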